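\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb,enumerate}
\def\c{\mathbb{C}}\def\r{\mathbb{R}}\def\n{\mathbb{N}}
\def\d{\mathbb{D}}\def\b{\mathbb{B}}\def\s{\mathbb{S}}
\def\cd{\overline{\mathbb{D}}}\def\cb{\overline{\mathbb{B}}}
\def\Lcal{\mathcal{L}}\def\Tcal{\mathcal{T}}\def\Bcal{\mathcal{B}}
\def\II{\mathrm{II}}\def\Res{\mathrm{Res}}\def\dist{\mathrm{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title[Complete bounded complex submanifolds]{Complex structure and curvature of complete bounded complex submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a bounded homogeneous domain is biholomorphic to a complete bounded complex submanifold of a Euclidean space if and only if it is a product of balls, and that every polydisc is a complete bounded embedded hypersurface. In contrast, every bounded homogeneous domain carries a complete K\"ahler metric with bisectional curvature at most $-1$. We also show that no complete $k$-dimensional complex submanifold of $\c^{2k}$ has strongly negative holomorphic sectional curvature.

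\smallskip
\noindent{\bf Keywords} Complete holomorphic embeddings, bounded symmetric domains, negative curvature.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020)} 32H02, 32M15, 32Q05, 53C42.
\end{abstract}
\maketitle

\section{Introduction}

A holomorphic immersion $F\colon M^k\to\c^n$ of a connected complex manifold is {\em complete} if it takes every divergent arc of $M^k$ to an arc of infinite length. It is an {\em embedding} if it is a homeomorphism onto its image. We call a curvature {\em strongly negative} if it is bounded above by a negative constant.

In 1977 Yang \cite{Y1,Y2} showed that a complete complex hypersurface of $\c^n$ cannot have strongly negative holomorphic sectional curvature. He noticed that a complete {\em bounded} complex submanifold would produce such curvature in higher codimension, and he asked whether one exists. Jones \cite{J} found the first example. Alarc\'on and L\'opez \cite{AL} found embedded curves in $\c^2$, and Globevnik \cite{G} found embedded hypersurfaces in all dimensions. See \cite{A} for a survey.

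With existence settled, one wants to know {\em which} complex manifolds solve Yang's problem. All bordered Riemann surfaces do (Alarc\'on and Forstneri\v c \cite{AF}), as do all bounded strictly pseudoconvex domains (Drinovec Drnov\v sek \cite{D}). The evident necessary condition is completeness of the Carath\'eodory--Reiffen metric, and every bounded convex or homogeneous domain satisfies it. Our main result exhibits a new obstruction and gives the full answer for homogeneous domains.

\begin{thm}\label{th:class}
For a bounded homogeneous domain $\Omega\subset\c^k$ the following are equivalent.
\begin{enumerate}[\rm (i)]
\item $\Omega$ admits a complete bounded holomorphic immersion into some $\c^n$.
\item $\Omega$ admits a complete holomorphic immersion into some $\c^n$ with strongly negative holomorphic sectional curvature.
\item $\Omega$ is biholomorphic to a product of balls.
\end{enumerate}
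In that case the immersions can be chosen to be embeddings.
\end{thm}

\begin{cor}
No irreducible bounded symmetric domain of rank at least two admits a complete bounded holomorphic immersion into a Euclidean space. In particular, some bounded convex domain of $\c^3$ admits none.
\end{cor}

For polydiscs we reach the lowest codimension.

\begin{thm}\label{th:poly}
For every $k\in\n$ there is a complete bounded holomorphic embedding of the polydisc $\d^k$ into $\c^{k+1}$.
\end{thm}

The case $k=1$ is due to Alarc\'on, Globevnik, and L\'opez \cite{AGL}, and products of their disc lie in $\c^{2k}$. For $k\ge2$ the constructions in \cite{G,AGL} do not identify the complex structure of the resulting hypersurface.

Yang's curvature problem also has an intrinsic side. He proved in \cite{Y0} that a bounded symmetric domain of rank at least two has no complete K\"ahler metric with bisectional curvature between two negative constants. Mok asked whether the upper bound alone can be achieved; see \cite{SZ}. Broder and Gaussier \cite{BG} recently obtained such metrics, in particular on products, from complete bounded immersions. Theorem \ref{th:class} shows that, among homogeneous domains, this method reaches only products of balls. Nevertheless the metrics always exist.

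\begin{thm}\label{th:metric}
Every bounded homogeneous domain, and in particular every bounded symmetric domain, carries a complete K\"ahler metric with holomorphic bisectional curvature at most $-1$.
\end{thm}

Finally, \cite[Corollary 1.2]{AL} provides complete bounded embedded $k$-dimensional submanifolds of $\c^{4k}$ with strongly negative holomorphic sectional curvature, and it is asked there whether $4k$ is optimal. We determine the optimal dimension for curves, and to within one in general.

\begin{thm}\label{th:dim}
If a complete holomorphic immersion $M^k\to\c^n$ has strongly negative holomorphic sectional curvature, then $n\geq 2k+1$. Bounded embedded examples exist for $(k,n)=(1,3)$, and for $n=2k+2$ and all $k$.
\end{thm}

The inequality $n\ge 2k$ is linear algebra, and the examples in $\c^{2k+2}$ follow at once from \cite{G}. The new assertions are the curve in $\c^3$ and the exclusion of $n=2k$ for $k\ge2$.

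We now describe the proofs. Every homogeneous domain other than a product of balls contains a closed copy of the three-dimensional Lie ball (Sec.\ \ref{sec:prelim}). Along its rank one directions, polynomials of degree $m$ are smaller on average than on the Shilov boundary, by a factor $m^{-1/4}$. This forces almost every rank one ray to have an image of finite length (Sec.\ \ref{sec:class}). Theorem \ref{th:poly} is proved by inserting long embedded discs into ever thinner tubular neighborhoods, one variable at a time (Sec.\ \ref{sec:poly}). The metric in Theorem \ref{th:metric} has an explicit bounded potential (Sec.\ \ref{sec:metric}). The bound in Theorem \ref{th:dim} comes from the resultant of the second fundamental form (Sec.\ \ref{sec:dim}).

Our methods leave two natural questions unanswered. For the proper version of the first, see \cite[Problem 2]{A}.

\begin{question}
Let $k\ge2$. Does the ball of $\c^k$ admit a complete bounded holomorphic embedding into $\c^{k+1}$? Does $n=2k+1$ occur in Theorem \ref{th:dim}?
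\end{question}

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$, $\langle\cdot,\cdot\rangle$, and $\ell(\cdot)$ for the Euclidean norm, Hermitian product, and length. The operator norm of a matrix is $\|\cdot\|$. The unit disc is $\d$, and the unit ball of $\c^2$ is $\b$. A map is holomorphic on a compact set if it is so on a neighborhood of it.

\subsection{Curvature}
We normalize the curvature of a K\"ahler metric by the identity
\[
\partial_w\partial_{\bar w}|V|^2=|\nabla_wV|^2-R(V,\bar V,w,\bar w)
\]
for local holomorphic vector fields $V$. The bisectional curvature is $R(v,\bar v,w,\bar w)/|v|^2|w|^2$. For $v=w$ it is the holomorphic sectional curvature.

The bisectional curvature is nonpositive if and only if all the functions $|V|^2$ are plurisubharmonic. This property is therefore preserved by sums of metrics. Both curvatures decrease on passing to complex submanifolds.

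For a holomorphic immersion $M\to\c^n$ one has $R(v,\bar v,w,\bar w)=-|\II(v,w)|^2$. Here the second fundamental form $\II$ is a holomorphic symmetric form with values in the quotient bundle $\c^n/TM$.

\subsection{Homogeneous domains}
Let $\Bcal_N$ be the domain of complex $N\times N$ matrices with $\|Z\|<1$. Its symmetric matrices form the Siegel disc, which the Cayley transform identifies with the space of symmetric matrices with positive definite imaginary part. For $N=2$ the Siegel disc is the {\em Lie ball}
\[
\Lcal=\{z\in\c^3\colon\|Z(z)\|<1\},\qquad
Z(z)=\begin{pmatrix}z_1+iz_2&iz_3\\ iz_3&z_1-iz_2\end{pmatrix}.
\]
We use two structure theorems. Cones are understood to be open, convex, and without lines.

\begin{enumerate}[\rm (H1)]
\item \cite{VGP} Every bounded homogeneous domain is biholomorphic to a Siegel domain
\[
D=\{(z,u)\in\c^p\times\c^q\colon \Im z-Q(u)\in V\}.
\]
Here $V\subset\r^p$ is a cone and $Q=(Q_1,\dots,Q_p)$ consists of Hermitian quadratic forms, with $Q(u)\in\overline V\setminus\{0\}$ for $u\ne0$. Moreover, the linear automorphisms $g$ of $V$ such that $g\circ Q=Q\circ l$ for some $l\in GL_q(\c)$ act transitively on $V$.

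\item (\cite{I}; see also \cite{GI}) Every homogeneous cone is linearly isomorphic to the set of positive definite elements of a space of real symmetric block matrices $(X_{ab})$ of the following form. The diagonal blocks are arbitrary multiples of the identity. The blocks $X_{ab}$, $a>b$, range independently over linear spaces $V_{ab}$, and $XX^t\in\r I$ for all $X\in V_{ab}$.
\end{enumerate}

\begin{lem}\label{lem:hom}
Let $\Omega$ be a bounded homogeneous domain.
\begin{enumerate}[\rm (i)]
\item Either $\Omega$ is biholomorphic to a product of balls, or there is a proper holomorphic embedding $\Lcal\to\Omega$.
\item There is a proper holomorphic embedding $\Omega\to\Bcal_N$ for some $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $D$ as in (H1), with $V$ realized as in (H2).

(i) Suppose that some $V_{ab}\ne0$, and choose $X\in V_{ab}$ with $XX^t=I$. Consider the complex affine $3$-space on which $u=0$ and $z$ has blocks $z_{bb}=\alpha I$, $z_{ab}=\beta X$, $z_{aa}=\gamma I$, the other diagonal blocks being $iI$ and the other blocks below the diagonal being zero. It meets $D$ in the set $\{\Im\alpha>0,\ \Im\alpha\,\Im\gamma>(\Im\beta)^2\}$, which is biholomorphic to $\Lcal$.

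Otherwise $V=\r_+^p$. The diagonal elements of the transitive group in (H1) form a subgroup of finite index in the divisible group $\r_+^p$, hence all of it. So the polynomial $\det(\sum s_jQ_j)$ is only multiplied by a constant when the variables $s_j$ are rescaled. It is therefore a monomial $c\prod s_j^{d_j}$ with $\sum d_j=q$. Since $Q_j\ge0$ and $\sum Q_j>0$, its degree $d_j$ in $s_j$ is the rank of $Q_j$. Write $Q_j(u)=|A_ju|^2$ with $A_j\colon\c^q\to\c^{d_j}$ linear. The map $(A_1,\dots,A_p)$ is injective, hence invertible. Thus $D\cong\prod_j\{\Im z_j>|u_j|^2\}$ is a product of balls.

(ii) The set $D_\r=\{(y,u)\in\r^p\times\c^q\colon y-Q(u)\in V\}$ is convex and contains no lines. The affine maps $(g,l)$ and $(y,u)\mapsto(y+Q(u+u_0)-Q(u),u+u_0)$ generate a group acting transitively on it. Hence the cone over $\{1\}\times D_\r$ is homogeneous. By (H2), $D_\r=\{L>0\}$ for an injective real affine map $L$ into the real symmetric matrices.

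Write $L(\Im z,u)=\Im\Lambda(z,u)$ with $\Lambda$ complex affine and symmetric. The kernel of the linear part of $\Lambda$ is a complex subspace of $\{\Im z=0,\ u=0\}$, so it is zero. Thus $\Lambda$ identifies $D$ with an affine slice of the Siegel half-space.
\end{proof}

\section{Homogeneous domains as complete bounded submanifolds}\label{sec:class}

Let $\Tcal$ be the set of vectors $(x+iy)/2$ with $x,y\in\r^3$ orthonormal. For $\zeta\in\Tcal$ the matrix $Z(\zeta)$ has rank one and norm one, so $t\mapsto t\zeta$, $0\le t<1$, is a divergent arc in $\Lcal$. For $x\in\s^2$ the matrix $Z(x)$ is unitary. We give $\Tcal$ and $\s^2$ their $SO(3)$-invariant probability measures. The former is also invariant under $\zeta\mapsto e^{i\theta}\zeta$.

Theorem \ref{th:class} will be deduced from the following more precise statement.

\begin{thm}\label{th:rays}
Let $F\colon\Lcal\to\c^n$ be holomorphic, and set $M(r)=\sup_{r\Lcal}|F|$. If
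\begin{equation}\label{eq:growth}
\int_0^1M(r)(1-r)^{-3/4}\,dr<\infty,
\end{equation}
then the arc $t\mapsto F(t\zeta)$, $0\le t<1$, has finite length for almost every $\zeta\in\Tcal$.
\end{thm}

The key is a comparison of norms. Invariant norms of this kind were studied systematically by Faraut and Kor\'anyi \cite{FK}; our case is elementary.

\begin{lem}\label{lem:norm}
Every homogeneous polynomial $P$ of degree $m\ge1$ on $\c^3$ satisfies
\[
\int_\Tcal|P|^2\le m^{-1/2}\int_{\s^2}|P|^2.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{th:rays}]
Expand $F=\sum P_m$ in homogeneous polynomials, and put $a_m=\int_{\s^2}|P_m|^2$. Parseval's identity on the circles $re^{i\theta}x$, $x\in\s^2$, gives $\sum a_mr^{2m}\le M(r)^2$. Homogeneous polynomials of different degrees are orthogonal on $\Tcal$. So Lemma \ref{lem:norm} gives, for $1/2\le t<1$,
\[
\int_\Tcal\Big|\frac{d}{dt}F(t\zeta)\Big|^2d\zeta\le\sum_{m\ge1}m^{3/2}t^{2m-2}a_m\le\frac{C}{(1-t)^{3/2}}\sum_m a_mt^m\le\frac{C\,M(\sqrt t)^2}{(1-t)^{3/2}}.
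\]
By the Cauchy--Schwarz inequality and \eqref{eq:growth}, the integral $\int_\Tcal\int_0^1|\frac d{dt}F(t\zeta)|\,dt\,d\zeta$ is finite.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:norm}]
Write $P=h+(z_1^2+z_2^2+z_3^2)P'$ with $h$ harmonic and homogeneous of degree $m$. The second summand vanishes on $\Tcal$ and is orthogonal to $h$ on $\s^2$. We may thus assume that $P=h$.

These harmonic polynomials form an irreducible representation of $SO(3)$ of dimension $2m+1$ in $L^2(\s^2)$. Let $\lambda$ be the functional of evaluation at $(1,i,0)/2$. Schur's orthogonality relations give
\[
\int_\Tcal|h|^2=\frac{\|\lambda\|^2}{2m+1}\int_{\s^2}|h|^2.
\]
Under rotations about the third axis, the representation splits into orthogonal lines with distinct weights, and $\lambda$ is an eigenfunctional. So $\lambda$ vanishes on all these lines but one. That line is spanned by $h_0=(z_1-iz_2)^m$, because $\lambda(h_0)=1$. Therefore
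\[
\|\lambda\|^{-2}=\int_{\s^2}|h_0|^2=\int_0^1(1-s^2)^mds\ge\int_0^{1/\sqrt m}(1-ms^2)\,ds=\frac2{3\sqrt m}.
\]
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:class}]
Every ball has a complete proper holomorphic embedding into a ball of higher dimension \cite{D}. Taking products, (iii) implies (i). Following Yang \cite{Y2}, compose such an embedding with a fixed curved graph, for instance
\begin{equation}\label{eq:graph}
\c^n\ni z\longmapsto(z,z_1^2,\dots,z_n^2)\in\c^{2n}.
\end{equation}
This map does not decrease lengths, and it has $\II(v,v)\neq0$ for $v\ne0$. So its holomorphic sectional curvature is strongly negative on bounded sets. Hence (iii) implies (ii).

Now suppose that (iii) fails, and let $\iota\colon\Lcal\to\Omega$ be given by Lemma \ref{lem:hom}. Let $F\colon\Omega\to\c^n$ be a holomorphic immersion. If $F$ is bounded, then $F\circ\iota$ satisfies \eqref{eq:growth}. If $F$ has strongly negative holomorphic sectional curvature, the Ahlfors--Schwarz lemma gives
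\[
\Big|\frac d{d\tau}F(\iota(\tau z))\Big|\le \frac{C}{1-|\tau|^2}\qquad(\tau\in\d,\ z\in\overline\Lcal).
\]
So $M(r)$ grows at most logarithmically, and \eqref{eq:growth} holds again. In both cases Theorem \ref{th:rays} provides a divergent arc $t\mapsto\iota(t\zeta)$ whose image has finite length. Thus $F$ is not complete.
\end{proof}

\section{The polydisc as a complete bounded hypersurface}\label{sec:poly}

The recursion rests on the following variant of the construction in \cite{AGL}. Condition (b) is what makes the limit a topological embedding. Its price is the alternative in (c).

\begin{lem}\label{lem:disc}
Let $0<r<s<\rho<1$, $0<\epsilon<1$, and $L>0$. There is a holomorphic embedding $\gamma=(x,w)\colon\cd\to\d\times\epsilon\d$ such that:
\begin{enumerate}[\rm (a)]
\item $|x(\zeta)-\zeta|<\epsilon$ for $|\zeta|\le\rho$.
\item $|x(\zeta)|>r$ for $|\zeta|\ge s$.
\item Every arc $\alpha\subset\cd$ from $\{|\zeta|=\rho\}$ to $\{|\zeta|=1\}$ either has $\ell(\gamma\circ\alpha)>L$ or contains a point where $|x|\le s$.
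\end{enumerate}
\end{lem}

\subsection{Proof of Theorem \ref{th:poly}}
For ${\bf s}=(s_1,\dots,s_k)\in(1/2,1)^k$, call a holomorphic embedding $F\colon\cd^k\to\c^{k+1}$ {\em ${\bf s}$-wide} if $\ell(F\circ\alpha)>1$ for every $a$ and every arc $\alpha$ from $\{|z_a|\le s_a\}$ to $\{|z_a|=1\}$. The map $F_0(z)=(4z,0)$ is wide with all $s_a=2/3$.

Assume that $F_{j-1}$ is ${\bf s}$-wide. By Cartan's Theorem B there is a holomorphic vector field $\nu\colon\cd^k\to\c^{k+1}$ transverse to $F_{j-1}$. For small $\epsilon_0>0$ the map
\[
T(z,w)=F_{j-1}(z)+w\,\nu(z)
\]
is biholomorphic near $\cd^k\times\epsilon_0\cd$. On this set it multiplies lengths by at least some $c>0$. Decreasing $\epsilon_0$, we find $\rho_0\in(\max s_a,1)$ such that, for every $a$,
\begin{equation}\label{eq:wide}
\ell(T\circ\alpha)>1\ \text{ for all arcs $\alpha\subset\cd^k\times\epsilon_0\cd$ from $\{|z_a|\le s_a\}$ to $\{|z_a|\ge\rho_0\}$.}
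\end{equation}
Indeed, otherwise the Arzel\`a--Ascoli theorem would give a limit arc contradicting wideness.

Let $i\in\{1,\dots,k\}$ be congruent to $j$ modulo $k$. Choose $\rho_j<1$ larger than $\rho_0$, $1-1/j$, and all earlier $\rho_l$. Put $r_j=2s_i-1$. Apply Lemma \ref{lem:disc} with $(r,s,\rho,L)=(r_j,s_i,\rho_j,1/c)$ and with $\epsilon=\epsilon_j<\min\{\epsilon_0,\rho_j-\rho_0,2^{-j}\}$. Define
\[
\pi_j(z)=(z_1,\dots,x(z_i),\dots,z_k),\qquad F_j(z)=T(\pi_j(z),w(z_i)).
\]
Then $F_j$ is a holomorphic embedding of $\cd^k$. We claim that it is wide once $s_i$ is replaced by $\rho_j$. For $a\ne i$ this follows from \eqref{eq:wide}. For $a=i$, consider an arc from $\{|z_i|=\rho_j\}$ to $\{|z_i|=1\}$. By (a), it starts at a point where $|x(z_i)|>\rho_0$. If it reaches $|x(z_i)|\le s_i$, then \eqref{eq:wide} applies. Otherwise its image has length greater than $cL=1$, by (c). This closes the induction.

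Each coordinate is treated infinitely often, so all the $s_a$, and hence $r_j$, tend to $1$. Write $|\cdot|_\infty$ for the maximum norm. By (a) and (b),
\begin{equation}\label{eq:pi}
|\pi_j(z)-z|_\infty<2^{-j}\ \text{ on }\rho_j\cd^k,\qquad |\pi_j(z)|_\infty\ge\min\{|z|_\infty-2^{-j},r_j\}\ \text{ on }\cd^k.
\end{equation}
Both $F_j-F_{j-1}$ on $\rho_j\cd^k$ and $F_j-F_{j-1}\circ\pi_j$ on $\cd^k$ are $O(\epsilon_j)$, with constants known before $\epsilon_j$ is chosen. Taking the $\epsilon_j$ small enough, we obtain the following for all $j\ge1$.
\begin{enumerate}[\rm (A)]
\item The $F_l$ converge on compact sets to a map $F\colon\d^k\to\c^{k+1}$. Moreover $|dF(v)|\ge\frac12|dF_{j-1}(v)|$ on the polydisc $\rho_0\cd^k$ of step $j$.
\item $\sum_{l>j}\sup_{\cd^k}|F_l-F_{l-1}\circ\pi_l|<\eta_j/3$, where
\[
\eta_j=\min\{|F_j(z)-F_j(z')|\colon|z-z'|_\infty\ge1/j\}>0.
\]
\end{enumerate}

By (B), $F$ is bounded, and by (A) it is an immersion. A divergent arc crosses infinitely many pairwise disjoint shells $\{\max s_a\le|z|_\infty\le\rho_0\}$. By (A) and \eqref{eq:wide}, each crossing contributes at least $1/2$ to the length of its image. So $F$ is complete.

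It remains to show that $F(z_m)\to F(z)$, with $z_m,z\in\d^k$, implies $z_m\to z$. Fix a large $j$. For $p\in\d^k$ let $p^*$ be a limit point of $\pi_{j+1}\circ\dots\circ\pi_l(p)$ as $l\to\infty$. By (B), $|F(p)-F_j(p^*)|\le\eta_j/3$. Hence $|z_m^*-z^*|_\infty<1/j$ for large $m$.

Put $R=\inf_{l>j}r_l$. By \eqref{eq:pi} we have $|p^*|_\infty\ge\min\{|p|_\infty,R\}-2^{-j}$ for all $p$, and $|p^*-p|_\infty\le2^{-j}$ if $|p|_\infty\le R-2^{-j}$. If $j$ is so large that $|z|_\infty+4/j<R$, these estimates give first $|z_m|_\infty\le R-2^{-j}$ and then $|z_m-z|_\infty\le3/j$, for large $m$. Thus $F$ is an embedding. \qed

\subsection{Proof of Lemma \ref{lem:disc}}
We use the labyrinths of \cite[Sec.\ 2]{AGL}, an idea going back to \cite{G}. Given $0<t<t'<1$, there are compact convex sets $T_1,\dots,T_m\subset t'\b$ (flat three-dimensional balls) with the following properties.
\begin{itemize}
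\item Each $T_a$ lies in a real hyperplane $H_a$ which has $t\cb\cup T_1\cup\dots\cup T_{a-1}$ strictly on one side.
\item Every arc from $t\cb$ to the sphere of radius $t'$ missing all the $T_a$ has length greater than $L/\epsilon$.
\end{itemize}

Let $C=\{(x,w)\in\cb\colon|x|\le r\}$, and let $K$ be the convex hull of $t\cb\cup C$. Discard those $T_a$ for which $H_a$ meets $C$. The set $H_a\cap\cb$ has diameter at most $2\sqrt{1-t^2}$. So, for $t$ close to $1$, the discarded sets lie in $\{|x|<s\}$.

Two polynomially convex compact sets strictly separated by a real hyperplane have polynomially convex union (Kallin's lemma \cite{S}). Hence the union of $K$ and the remaining $T_a$ is polynomially convex. The same holds if each $T_a$ is shrunk towards one of its points outside the line $\{w=0\}$.

The Forstneri\v c--Rosay theorem (\cite{FR}; see \cite[Sec.\ 4.12]{F}) asserts the following. Suppose that automorphisms of $\c^2$ are prescribed on finitely many disjoint compact convex sets, that the images are disjoint, and that both unions are polynomially convex. Then a single automorphism approximates them all. We obtain an automorphism $\Psi$, as close as we wish to the identity on $K$, that moves the remaining $T_a$ off $\{w=0\}$.

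Put $\sigma(\zeta)=\Psi^{-1}(\zeta,0)$, and let $U$ be the component of $\sigma^{-1}(\b)$ containing $0$. It is bounded, and it is simply connected by the maximum principle. Let $\phi\colon\d\to U$ be the conformal map with $\phi(0)=0$ and $\phi'(0)>0$. Then $(\tilde x,\tilde w)=\sigma\circ\phi\colon\d\to\b$ is a proper embedding that misses the remaining $T_a$.

Let $t\to1$ and $\sup_K|\Psi-{\rm Id}|\to0$. Then $\sigma(\zeta)\to(\zeta,0)$ on compact subsets of $\d$, so $\liminf\phi'(0)\ge1$. Since $\tilde x$ maps $\d$ to $\d$, the Schwarz--Pick lemma gives $\phi'(0)\to1$. By the Schwarz lemma and Montel's theorem, $\tilde x$, $\phi^{-1}$, and $\phi$ all tend to the identity on compact subsets of $\d$. In particular $\sigma\circ\phi(\rho\cd)\subset t\cb$ eventually.

If $|\tilde x(\zeta)|\le r$, then $\sigma(\phi(\zeta))\in K$ and $\Psi$ sends this point to $(\phi(\zeta),0)$. So $|\phi(\zeta)|\le r+o(1)$, and hence $|\zeta|\le r+o(1)$.

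Fix $t$ and $\Psi$ far enough along, and set $\gamma(\zeta)=(\tilde x(\tau\zeta),\epsilon\tilde w(\tau\zeta))$ with $\tau<1$ close to $1$. Then (a) and (b) hold. By properness we may assume that $\sigma\circ\phi$ maps $\{|\zeta|=\tau\}$ outside $t'\b$. An arc as in (c) on which $|x|>s$ then corresponds to an arc that crosses the shell and misses all the $T_a$, discarded or not. Multiplying the second coordinate by $\epsilon$ leaves its length greater than $L$. \qed

\section{K\"ahler metrics with strongly negative bisectional curvature}\label{sec:metric}

Completeness and the curvature bound pass to closed complex submanifolds. So, by Lemma \ref{lem:hom}(ii) and scaling, Theorem \ref{th:metric} reduces to the following result.

\begin{thm}\label{th:explicit}
Let $r_j=1-2^{-j}$. The function
\[
\prod_{j\ge1}\det(I-r_j^2ZZ^*)^{-1/j^3}
\]
is a bounded potential of a complete K\"ahler metric on $\Bcal_N$ with strongly negative bisectional curvature.
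\end{thm}

The negativity comes from exponentiating a potential, an operation familiar from Calabi's work \cite{C}.

\begin{lem}\label{lem:exp}
Let $g$ be a K\"ahler metric with potential $\varphi$ and nonpositive bisectional curvature. Then the metric $\tilde g=e^\varphi(g+|\partial\varphi|^2)$, with potential $e^\varphi$, has bisectional curvature at most $-e^{-\varphi}(1+|\partial\varphi|_g^2)^{-2}$.
\end{lem}

\begin{proof}
In suitable holomorphic coordinates centered at a given point,
\[
\varphi=2\Re f+|z|^2+q(z)+O(|z|^5).
\]
Here $f$ is holomorphic, $q$ has bidegree $(2,2)$, and $R(v,\bar v,w,\bar w)=-\partial_v\partial_{\bar v}\partial_w\partial_{\bar w}q$. The metric $\tilde g$ is induced on the hypersurface $\{\lambda=e^{f(z)}\}$ by the potential $|\lambda|^2e^{\varphi-2\Re f}$. In the coordinates $\lambda$ and $y=\lambda z$, this potential is
\[
|\lambda|^2+|y|^2+|\lambda|^{-2}\big(\tfrac12|y|^4+q(y)\big)+O(|y|^5).
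\]
At the point $(\lambda_0,0)$, where $\lambda_0=e^{f(0)}$, it has no cubic terms. So its curvature is read off from the quartic ones. The tangent vector to the hypersurface over $v$ has $y$-component $\lambda_0v$, and $|\lambda_0|^2=e^{\varphi(0)}$. Hence
\[
\tilde R(v,\bar v,w,\bar w)\le-e^\varphi\big(|v|_g^2|w|_g^2+|\langle v,w\rangle_g|^2-R(v,\bar v,w,\bar w)\big)\le-e^\varphi|v|_g^2|w|_g^2.
\]
To finish, note that $\tilde g\le e^\varphi(1+|\partial\varphi|^2_g)\,g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:explicit}]
The function $\psi=-\log\det(I-ZZ^*)$ is a potential of the symmetric metric $b$ of $\Bcal_N$, which has nonpositive bisectional curvature. For a tangent vector $V$ at $Z$, put $W=(I-ZZ^*)^{-1/2}V(I-Z^*Z)^{-1/2}$. Then $|V|_b^2={\rm tr}\,WW^*$ and $\partial\psi(V)={\rm tr}\,WZ^*$. Thus $|\partial\psi(V)|^2\le N|V|_b^2$.

Let $\psi_j(Z)=\psi(r_jZ)$, with associated metric $b_j$. Put $\varphi=\sum j^{-3}\psi_j$ and $g=\sum j^{-3}b_j$. The series converge smoothly on compact sets, and $g$ has nonpositive bisectional curvature. Since $0\le\psi_j\le Nj\log2$, the function $\varphi$ is bounded. The Cauchy--Schwarz inequality gives $|\partial\varphi|_g^2\le N\sum j^{-3}$. By Lemma \ref{lem:exp}, the metric $\tilde g\ge g$ with potential $e^\varphi$ has strongly negative bisectional curvature.

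It remains to check that $g$ is complete. Along a smooth arc, $t=\|Z\|$ is locally Lipschitz. At almost every point with $t>0$ one has $t'=\Re\langle Z'x,y\rangle$, where $x,y$ are unit vectors with $Zx=ty$ and $Z^*y=tx$. Evaluating $W$ on these vectors, at the point $r_jZ$, gives
\[
|Z'|_{b_j}\ge\frac{r_j|t'|}{1-r_j^2t^2}\ge2^{l-3}|t'|\qquad\text{if $t\ge r_l$ and $j\ge l$.}
\]
Now $\sum_{j\ge l}j^{-3}\ge1/(2l^2)$ and $r_{l+1}-r_l=2^{-l-1}$. So an arc crossing $\{r_l\le\|Z\|\le r_{l+1}\}$ has $g$-length at least $1/(16\sqrt2\,l)$ there. The harmonic series diverges, so $g$ is complete.
\end{proof}

\section{The codimension of strongly negatively curved submanifolds}\label{sec:dim}

In this section we prove Theorem \ref{th:dim}. The ball of $\c^{k+1}$ contains a complete closed complex hypersurface \cite{G}. Its image under \eqref{eq:graph} is the required example in $\c^{2k+2}$. We turn to the other two assertions.

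\subsection{The lower bound}
We recall the properties of the resultant of a homogeneous quadratic map $Q\colon\c^k\to\c^k$; see \cite[Ch.\ 13]{GKZ}. It is a homogeneous polynomial $\Res(Q)$ of degree $d=k2^{k-1}$, which vanishes exactly when $Q$ has a nontrivial zero. It equals $1$ at $Q_0(v)=(v_1^2,\dots,v_k^2)$. For linear maps $A$ and $B$,
\begin{equation}\label{eq:res}
\Res(A\circ Q\circ B)=(\det A)^{2^{k-1}}(\det B)^{2^k}\Res(Q).
\end{equation}

\begin{lem}\label{lem:res}
If $|Q(v)|\ge\mu|v|^2$ for all $v$, then $|\Res(Q)|\ge\mu^d$.
\end{lem}

\begin{proof}
Since $|Q_0(v)|\le|v|^2$, the map $Q+tQ_0$ has no nontrivial zero for $|t|<\mu$. So all $d$ roots of the monic polynomial $t\mapsto\Res(Q+tQ_0)$ have modulus at least $\mu$.
\end{proof}

Let $F\colon M^k\to\c^n$ be complete, with $|\II(v,v)|\ge\mu|v|^2$ for some $\mu>0$. Fewer than $k$ quadratic forms on $\c^k$ have a common nontrivial zero, so $n\ge2k$. Suppose that $n=2k$. We may assume that $M$ is simply connected.

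The standard holomorphic volume form of $\c^n$ identifies $\det(\c^n/TM)$ isometrically with the canonical bundle $K_M$. By \eqref{eq:res}, $\Res(\II)$ is then a holomorphic section of $K_M^{\otimes m}$, where $m=3\cdot2^{k-1}$. By Lemma \ref{lem:res}, its norm is bounded away from zero. Taking an $m$-th root, we obtain a holomorphic $k$-form $\Theta$ on $M$ with $|\Theta|\ge c>0$.

Order the coordinates so that $(F_1,\dots,F_{k-1})$ is a submersion somewhere. By Sard's theorem it has a nonempty regular fiber. Let $\Sigma$ be a component of that fiber; for $k=1$ take $\Sigma=M$. The curve $\Sigma$ is closed in $M$, hence complete. The equation
\[
\Theta=dF_1\wedge\dots\wedge dF_{k-1}\wedge\theta
\]
defines a holomorphic $1$-form $\theta$ on $\Sigma$. Since $|dF_a|\le1$ for all $a$, we have $|\theta|\ge c$.

Thus $|\theta|^2$ is a complete flat metric. The universal cover of $\Sigma$ is therefore $\c$, with $\theta=d\zeta$. On it $|dF/d\zeta|\le1/c$, so $F(\Sigma)$ is a line by Liouville's theorem. Then $\II(v,v)=0$ for $v$ tangent to $\Sigma$, a contradiction. \qed

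\subsection{A curve in $\c^3$}
The holomorphic sectional curvature of an immersed disc $F$ is $-\kappa_F^2$, where $\kappa_F=|F'\wedge F''|/|F'|^3$. We push the boundary orthogonally to the position vector, as in \cite{N,AF}, but along parabolas chosen to preserve the inequality $\kappa>1$. Put $\rho=1/8$.

\begin{lem}\label{lem:step}
Let $F\colon\cd\to\c^3$ be a holomorphic immersion with $|F|<\rho$ and $\kappa_F>1$. Let $a\colon b\d\to(0,1/8]$ be continuous, and let $r,\epsilon\in(0,1)$. There is a holomorphic embedding $G\colon\cd\to\c^3$ such that:
\begin{enumerate}[\rm (a)]
\item $\kappa_G>1$ on $\cd$.
\item $|G-F|<\epsilon$ on $r\cd$, and $|G|^2>|F|^2-\epsilon$ on $\cd$.
\item $a^2/2<|G|^2-|F|^2<3a^2/2$ on $b\d$.
\item For some $r<r'<r''<1$, every arc crossing $\{r'\le|z|\le r''\}$ has $G$-length greater than $(\min a)/16$ there.
\end{enumerate}
\end{lem}

\begin{proof}
On $b\d$ let ${\bf n}$ be the unit vector along the component of $F''$ orthogonal to $F'$. Perturb the projection of $F$ to ${\bf n}^\perp$ slightly, to a continuous section $p$ of ${\bf n}^\perp$ with $\langle p,F'\rangle\ne0$ on the circle. Choose a continuous unit field $\nu$ orthogonal to ${\bf n}$ and $p$. Then $F'$ and $\nu$ span ${\bf n}^\perp$, and $\langle\nu,F\rangle$ is as small as we wish.

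Let $A$ and $B$ be Laurent polynomial maps close to $a\nu$ and $a^2{\bf n}$ on $b\d$. Then $\Pi={\rm span}(F',A)$ is a plane. Since $(1+2a)^3<2$, we have on $b\d$
\begin{gather}
\dist(F'',\Pi)>|F'|^2,\label{eq:1}\\
2|A|^2\dist(B,\Pi)>|A|(|A|+2|B|)^3,\qquad |A|-2|B|>a/2.\label{eq:2}
\end{gather}
For $|t|\le1$, the quantity $|F+tA+t^2B|^2-|F|^2$ lies between $\frac34|t|^2a^2$ and $\frac43|t|^2a^2$ on $b\d$, up to an arbitrarily small error.

Put $G=F+z^NA+z^{2N}B$. For large $N$ this map is holomorphic on $\cd$ and satisfies (b) and (c). With $t=z^N$ and $\lambda=N/z$, we have near $b\d$
\begin{align*}
G'&=F'+\lambda t(A+2tB)+O(|t|),\\
G''&=F''+\lambda^2t(A+4tB)+O(N|t|),\\
G'\wedge G''&=F'\wedge F''+\lambda^2t\,F'\wedge A+2\lambda^3t^3A\wedge B+O(N|t|+N^2|t|^2).
\end{align*}
On $\{1/2\le|t|\le3/4\}$ the first line gives $|G'|\ge\frac13(\min a)|dt/dz|$ for large $N$. This proves (d).

Suppose that for infinitely many $N$ there is a point $z_N\in\cd$ at which $G'=0$ or $\kappa_G\le1$. Since $G\to F$ on compact subsets of $\d$, we may assume that $z_N$ converges to a point of $b\d$. We may also assume that $N|t|$ has a limit $L\in[0,\infty]$ along this sequence.
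\begin{itemize}
\item If $L=0$, then $G'=F'+o(1)$ and $|G'\wedge G''|\ge|F'|\,\dist(F'',\Pi)-o(1)$. This contradicts \eqref{eq:1}.
\item If $0<L<\infty$, then $|G'|$ stays between positive constants while $|G'\wedge G''|\to\infty$, because $F'\wedge A\neq0$. This is again a contradiction.
\item If $L=\infty$, then $G'/(\lambda t)=A+2tB+o(1)$ and
\[
\frac{G'\wedge G''}{(\lambda t)^3}=A\wedge\Big(2B-\frac{F'}{\lambda t^2}\Big)+o(1).
\]
The norm of the right side is at least $2|A|\,\dist(B,\Pi)-o(1)$. This contradicts \eqref{eq:2}.
\end{itemize}
So $G$ is an immersion satisfying (a) for large $N$. A generic small perturbation of a compact curve in $\c^3$ is an embedding, and all four conditions are open.
\end{proof}

To conclude, start with $F_0(z)=(z,z^2,0)/16$, which has $|F_0|<\rho$ and $\kappa_{F_0}>1$. Given $F_{j-1}$, put $d_{j-1}=\rho^2-|F_{j-1}|^2$ on $b\d$. Let $F_j$ be given by the lemma with $a=a_j=(d_{j-1}/(2j))^{1/2}$. By (c),
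\[
\Big(1-\frac3{4j}\Big)d_{j-1}<d_j<\Big(1-\frac1{4j}\Big)d_{j-1}.
\]
Thus $|F_j|<\rho$, $\max d_j\to0$, and $\min d_j\ge cj^{-3/4}$. In particular $\min a_j\ge c'j^{-7/8}$, which is not summable.

Choose the radii $r_j\to1$ so that $r_j\d$ contains all the earlier annuli in (d). If $\epsilon_j<2^{-j}$ decreases fast enough, the $F_j$ converge to an injective immersion $F\colon\d\to\c^3$ with $\kappa_F\ge1$, for which the $j$-th annulus has width at least $(\min a_j)/32$. So $F$ is complete.

The maximum principle gives $|F|<\rho$. By (b) we have $|F|^2\ge|F_j|^2-2^{-j}$ for all $j$, so $|F|\to\rho$ at $b\d$. Hence $F$ is a proper embedding into the ball of radius $\rho$. This completes the proof of Theorem \ref{th:dim}. \qed

\end{document}
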